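\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}

\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Th}{\mu_{\mathrm{Th}}}
\newcommand{\bTh}{\bar\mu_{\mathrm{Th}}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\eps}{\epsilon}

\title{The growth of mapping classes with a bound on the stretch factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count the mapping classes of a closed surface that move a point of Teichm\"uller space by at most $R$ and have stretch factor at most $e^T$. Let $h$ be the dimension of Teichm\"uller space. The number of pseudo-Anosov ones is asymptotic to $c\,e^{h(R+T)/2}$ as $T$ and $R-T$ tend to infinity, at arbitrary relative speeds. The constant involves the volume of a moduli space of triples of measured foliations, which we prove to be finite. The number of the remaining ones is $\exp\big(\frac h2R+(\frac h2-1)T+o(R)\big)$, uniformly for $0\le T\le R$.
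\end{abstract}

\maketitle

\section{Introduction}

{\bf Statement of the main result.}
Let $S$ be a closed oriented surface of genus at least two, $\Gamma$ its mapping class group, $(\T,d)$ its Teichm\"uller space with the Teichm\"uller metric, and $h=\dim_{\mathbb R}\T$. Write $\Th$ for the Thurston measure on the space $\MF$ of measured foliations, and $\|F\|_X$ for the square root of the extremal length of $F$ on $X\in\T$. Put
$$\Lambda(X,Y)=\Th\{F:\|F\|_X\|F\|_Y\le1\}.$$
Athreya, Bufetov, Eskin and Mirzakhani \cite{ABEM} proved that
\begin{equation}\label{abem}
\#\{\psi\in\Gamma: d(X,\psi Y)\le R\}\sim\frac{\Lambda(X,X)\Lambda(Y,Y)}{\mathfrak m}\,e^{hR}.
\end{equation}
Here $\mathfrak m$ is the Masur--Veech volume of moduli space, which we normalize by (\ref{abem}).

The basic conjugacy invariant of $\psi\in\Gamma$ is its translation length $\tau(\psi)=\lim d(X,\psi^nX)/n$. If $\psi$ is pseudo-Anosov, $e^{\tau(\psi)}$ is its stretch factor. In negative curvature, restricting an orbit count to one conjugacy class halves the exponent. We count all conjugacy classes with $\tau\le T$ at once, and let $T$ vary freely with $R$. Let $\N(R,T)$ be the number of pseudo-Anosov $\psi$ with
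$$d(X,\psi Y)\le R\qquad\text{and}\qquad\tau(\psi)\le T,$$
and let $\N^\circ(R,T)$ be the number of all other $\psi$ satisfying these inequalities. The group $\Gamma$ acts properly on a conull open subset of $\MF^3$. Let $\mathfrak v$ be the volume, for $\Th^3$ and in the orbifold sense, of
$$\Gamma\backslash\{(F_1,F_2,F_3): i(F_1,F_2)\le1,\ i(F_2,F_3)\le1,\ i(F_3,F_1)\le1\}.$$

\begin{introthm}\label{main}
For $X,Y\in\T$ there is a constant $C$ such that $\N(R,T)\le Ce^{h(R+T)/2}$ for all $R,T\ge0$. Moreover $0<\mathfrak v<\infty$, and
$$\N(R,T)\sim\frac{\mathfrak v\,\Lambda(X,Y)}{2\,\mathfrak m^2}\;e^{\frac h2(R+T)}\qquad\text{as }\min\{T,R-T\}\to\infty.$$
\end{introthm}

\begin{introthm}\label{second}
As $R\to\infty$, uniformly for $0\le T\le R$,
$$\log\N^\circ(R,T)=\frac h2R+\Big(\frac h2-1\Big)T+o(R).$$
\end{introthm}

Together these give sharp large deviations for the stretch factor.

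\begin{introcor}
Fix $0<\theta<1$, and choose $\psi$ uniformly among the elements with $d(X,\psi Y)\le R$. The probability that $\tau(\psi)\le\theta R$ is asymptotic to a positive constant times $e^{-h(1-\theta)R/2}$. Conditioned on this event, the probability that $\psi$ is not pseudo-Anosov is $e^{-\theta R+o(R)}$.
\end{introcor}

\medskip
{\bf Previous works.}
The growth of one conjugacy class was found by Huber \cite{Hu} for hyperbolic surfaces, and studied in negative curvature by Parkkonen and Paulin \cite{PP} and Honaryar \cite{Ho1}. In Teichm\"uller space, Han \cite{Ha1,Ha2} showed that the conjugates of a suitable power of a pseudo-Anosov element, and the Dehn twists, grow like $e^{hR/2}$ up to constants. Honaryar \cite{Ho2} found asymptotics for the number of conjugates of a pseudo-Anosov element whose axis meets a ball. In these results the conjugacy class is fixed. In Theorem \ref{main} the number of classes is asymptotic to $e^{hT}/hT$, by Eskin and Mirzakhani \cite{EM}.

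Maher \cite{Mah} proved that almost all elements counted in (\ref{abem}) are pseudo-Anosov. Dowdall and Masur \cite{DM} showed that the elements of finite order have growth exponent $h/2$, and the reducible ones exponent $h-1$. These are the exponents at the two ends, $T=0$ and $T=R$, of Theorem \ref{second}. At $T=0$ the theorem bounds the larger set of all elements of zero entropy. We know of no earlier count in the intermediate range.

\medskip
{\bf Junction counts.}
In a free group, an element of length $R$ and translation length $T$ is a reduced product $wvw^{-1}$ with $|v|=T$ and $|w|=(R-T)/2$. This explains the exponent in Theorem \ref{main}. In $\T$ the corresponding decomposition can fail badly, because the thin part looks like a product with the supremum metric. Proposition \ref{decomp} confines the failure to a \emph{junction}, a portion of $\psi$ that makes little progress in the curve graph. Theorem \ref{junction} shows that large junctions are exponentially rare.

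To prove Theorem \ref{junction}, we cut the geodesic from $X$ to $\psi X$ into about $\sqrt R$ steps, most of which split as a product of motions in subsurfaces. Almost every such motion either retraces another one, up to a mapping class, or contributes to $\tau(\psi)$. A motion that retraces an earlier one is almost free to describe.

The idea of weighting a subsurface by the dimension of its Teichm\"uller space comes from \cite{EM} and from the complexity length of \cite{DM}. That cancellation of subsurface projections halves the exponent for finite order elements is the insight of \cite{DM}; see also Tao \cite{Tao}. Our proof uses no result of \cite{DM}.

\medskip
{\bf Remarks.}
\begin{enumerate}[(i)]
\item Theorem \ref{main} cannot be extended to all mapping classes in its full range. Multitwists have $\tau=0$, and their number is at least a constant times $Re^{hR/2}$ \cite{Ha2}. For the same reason $o(R)$ cannot be replaced by $O(1)$ in Theorem \ref{second}.
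\item We do not obtain an error term in Theorem \ref{main}, nor the subexponential factor in Theorem \ref{second}.
\end{enumerate}

\medskip
{\bf Notation and conventions.}
We fix $o\in\T$ and write $|g|=d(o,go)$ and $\|F\|=\|F\|_o$. Two objects in a curve graph are \emph{close} if their distance is bounded in terms of $S$ and $o$ alone. We fix a constant $K$ much larger than all such bounds that occur below; none of them depends on $K$. The letter $C$ denotes a constant that may depend on $S,o,K,X,Y$ and may change from line to line. It depends on another parameter only if this is shown by a subscript.

\section{Background}

{\bf Foliations.} By \cite{GM,Ke},
\begin{equation}\label{ext}
\|F\|_X=\max_{\|G\|_X\le1}i(F,G),\qquad e^{d(X,Y)}=\max\{i(F,G):\|F\|_X\le1,\ \|G\|_Y\le1\}.
\end{equation}
Call $F\neq0$ \emph{generic} if $i(F,G)=0$ only for multiples $G$ of $F$. Almost every foliation is generic \cite{Mas}. Two non-proportional generic foliations $F,F'$ \emph{fill}, that is, $i(F,\cdot)+i(F',\cdot)\ge c\|\cdot\|$ for some $c>0$.

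If $go\ne o$, let $\xi_g$ be the foliation of norm one that is contracted along $[o,go]$, so that $\|\xi_g\|_{go}=e^{-|g|}$. On the unit sphere of $\MF$ define $\bTh(A)=\Th([0,1]\cdot A)$. The bisector theorem \cite[Theorem 2.10]{ABEM} (see also \cite{AH1}) says that, vaguely as $r\to\infty$,
\begin{equation}\label{bisector}
e^{-hr}\sum_{g}\delta_{(e^{|g|-r}\xi_g,\ \xi_{g^{-1}})}\longrightarrow\mathfrak m^{-1}\,\Th\otimes\bTh .
\end{equation}
In particular $\#\{g:|g|\le r\}\le Ce^{hr}$ for all real $r$.

\medskip
{\bf Subsurface projections.} We follow \cite{MM2}. A \emph{domain} is a connected essential subsurface other than a pair of pants; $S$ and annuli are allowed. An annulus is contained in a non-annular domain only if its core is essential, that is, non-peripheral, there. Domains \emph{overlap} if they are neither nested nor disjoint. We write $\pi_U$ for the projection to the curve graph $\C(U)$, and $d_U$ for the distance between projections. A curve \emph{meets} $U$ if its projection is nonempty. For an annulus with core $\alpha$ we write $\pi_\alpha$ and $d_\alpha$. We also use the signed integer twisting $\tw_\alpha(x,y)$, which is additive and $\Gamma$--equivariant up to bounded error.

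Markings are complete and clean. Each is at bounded distance from the orbit of the Bers marking $\mu$ of $o$, and has a stabilizer of bounded order. For non-annular $V$, let $h_V=\dim\MF(V)$. This is twice the number of essential curves in a pants decomposition of $V$. A marking $x$ projects to a marking $x|_V$ of $V$. If $\partial V$ lies in the base of $x$, then $x|_V$ is the part of $x$ inside $V$. Put
$$D_V(x,y)=\log i(x|_V,y|_V),\qquad D=D_S .$$
The following hold for a constant $M$.
\begin{enumerate}[(B1)]
\item Curve graphs are uniformly hyperbolic. The stable translation length on $\C(V)$ of a pseudo-Anosov map of $V$ is bounded below by a positive constant \cite{MM1}.
\item If $U\subsetneq V$ and $d_U(x,y)\ge M$, every geodesic of $\C(V)$ from $\pi_V(x)$ to $\pi_V(y)$ has a vertex that does not meet $U$ \cite{MM2}.
\item If $U,U'$ overlap and $x$ meets both, then $\min\{d_U(x,\partial U'),d_{U'}(x,\partial U)\}\le M$ \cite{Be}.
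\item For each large threshold, $D_V(x,y)$ is comparable, up to additive and multiplicative constants, to the sum over $U\subseteq V$ of the $d_U(x,y)$ that exceed the threshold, with $\log d_U$ in place of $d_U$ for annuli. Also $D(\mu,g\mu)=|g|+O(1)$, and likewise in the Teichm\"uller space of $V$ \cite{CR}.
\item For large $r$, each orbit of markings of $V$ contains $\asymp e^{h_Vr}$ markings within $D_V$--distance $r$ of a given marking. Each orbit of curves in $S$ contains $\asymp e^{hr}$ curves $\alpha$ with $i(\alpha,\mu)\le e^r$ \cite{ES}.
\end{enumerate}

We need two elementary inequalities. If a collection $F$ of curves fills $V$, then
\begin{equation}\label{submult}
i(a,b)\le C\,i(a,F)\,i(F,b)
\end{equation}
for all collections $a,b$ of curves in $V$. Indeed, two geodesic arcs cross at most twice in a complementary region of $F$. Thus $D_V$ satisfies the triangle inequality up to an additive constant. Next, if $x$ is a marking of $V$ with base $P$ and $\gamma$ is a curve in $V$, Dehn--Thurston coordinates give
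\begin{equation}\label{DT}
i(\gamma,x)\le C\big(1+i(\gamma,P)\big)\big(1+\max_{\alpha\in P}d_\alpha(\gamma,x)\big),
\end{equation}
where the maximum is over the curves that $\gamma$ crosses.

From hyperbolic geometry \cite{CDP} we use quasi-axes, the approximation of a bounded number of points by a tree, and the following local-to-global principle.
\begin{enumerate}[(B6)]
\item Let $q_i=f^iq_0$ for an isometry $f$ of a curve graph, and let $H$ be the Gromov product $(q_{-1}|q_1)_{q_0}$. Suppose $d(q_0,q_1)-2H\ge K$. Remove length $H$ from both ends of each segment $[q_i,q_{i+1}]$, $0\le i<p$. Then $[q_0,q_p]$ passes close to the remaining segments, in their natural order.
\end{enumerate}

\medskip
{\bf Teichm\"uller geodesics.} Parametrize $[o,go]$ by arc length $t$. Choose Bers markings along it, starting at $\mu$ and ending at $g\mu$, and let $P_t$ be their bases. By Rafi's work \cite{R1,R2}, in the form given in \cite[\S\S2.6--2.7]{DDM}, each curve $\alpha$ has a closed, possibly empty, \emph{thin interval} $I_\alpha\subset(0,|g|)$ with the following properties. On $I_\alpha$ we have $\alpha\in P_t$. Off $I_\alpha$ the hyperbolic length of $\alpha$ is bounded below. If $\alpha\subset\partial U$, the projection to $U$ moves a bounded amount during any time interval that misses $I_\alpha$. Moreover, projections to non-annular domains satisfy the reverse triangle inequality up to a constant.

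\section{Markings along a geodesic}\label{markings}

This section collects the geometric estimates used later. Say that $y$ lies \emph{between} $y_-$ and $y_+$ if
$$d_U(y_-,y)+d_U(y,y_+)\le d_U(y_-,y_+)+B\qquad\text{for every domain }U,$$
where $B$ is a fixed large constant.

For each $\alpha$ with $t\in I_\alpha$, twist the Bers marking at time $t$ about $\alpha$ until its projection $\pi_\alpha$ is close to $\pi_\alpha(\mu)$. Call the result $\mu_t$. After enlarging $M$, we have the following.
\begin{enumerate}[(M1)]
\item $i(P_s,P_t)\le Ce^{|s-t|}$.
\item $d_U(\mu_s,\mu_t)\le M$ if $[s,t]$ misses $I_\alpha$ for some $\alpha\subset\partial U$.
\item $\pi_\alpha(\mu_t)$ is close to $\pi_\alpha(\mu)$ for $t\le\max I_\alpha$, and to $\pi_\alpha(g\mu)$ afterwards. Also $|\tw_\alpha(\mu,g\mu)|\le Ce^{|I_\alpha|}$.
\item If $r\le s\le t$, then $\mu_s$ lies between $\mu_r$ and $\mu_t$. For non-annular $V$, the path $\pi_V(\mu_t)$ is coarsely continuous, so it follows a geodesic of $\C(V)$ coarsely monotonically.
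\end{enumerate}
Here (M1) follows from (\ref{ext}), since Bers curves have bounded extremal length. For the bound in (M3), take curves of bounded length crossing $\alpha$ just before and just after $I_\alpha$. By (\ref{ext}) they intersect at most $Ce^{|I_\alpha|}$ times, and this bounds their relative twisting. The rest is immediate from the construction. In this section $V$ is non-annular and $\ell\ge1$.

\begin{lemma}\label{speed}
Let $x,y$ be markings with bases $P_s,P_t$, both containing $\partial V$. Suppose $E\ge1$ and $d_\alpha(x,y)\le E$ for all $\alpha\in P_s\cup P_t$ essential in $V$. Then $D_V(x,y)\le|s-t|+2\log E+C$.
\end{lemma}

\begin{proof}
By (M1) and (\ref{DT}), each base curve of $y|_V$ intersects $x|_V$ at most $CEe^{|s-t|}$ times. Now apply (\ref{DT}) to the curves of $x|_V$ and the marking $y|_V$.
\end{proof}

Call $[s,t]$ \emph{$\ell$--regular for $V$} if $\partial V\subset P_u$ for all $u\in[s,t]$, and every curve $\alpha$ essential in $V$ with $I_\alpha\cap[s,t]\neq\emptyset$ has $|I_\alpha|\le\ell$. Subintervals inherit this property.

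\begin{lemma}\label{progress}
Let $[s,t]$ be $\ell$--regular for $V$. Then $D_V(\mu_s,\mu_t)\le t-s+C\ell$. If $d_V(\mu_s,\mu_t)\le10K$, then $D_V(\mu_s,\mu_t)\le C\ell$.
\end{lemma}

\begin{proof}
The first claim follows from (M3) and Lemma \ref{speed}. For the second, write $d_U(J)$ for the $d_U$--distance between the markings at the ends of an interval $J$. Fix $M_1$ much larger than $M$ and $B$. Say that $J$ \emph{moves in $W$} if $d_U(J)\ge M_1$ for some $U\subseteq W$.

Let $W\subseteq V$ be non-annular, and let $J\subset[s,t]$ satisfy $d_W(J)\le K'$. We claim that $J$ contains at most $C_{K'}$ intervals that have disjoint interiors, are longer than $\ell$, and move in $W$. We use induction on $h_W$. By (M4), boundedly many of the intervals have $d_W\ge M_1$. For each of the others there is $U\subsetneq W$ with $d_U(J)\ge M_1-2B$. Fix a geodesic of $\C(W)$ between the projections of the ends of $J$. By (B2), $U\subseteq W'$, where $W'$ is the annulus about one of its vertices $\beta$ or a component of $W\setminus\beta$. There are at most $C_{K'}$ such $W'$.

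By regularity, $I_\beta$ meets at most two of our intervals. The others lie on the two sides of $I_\beta$, where $d_{W'}\le M$ by (M2). If $W'$ is an annulus, none of them moves in $W'$. Otherwise the induction hypothesis bounds the number that do. This proves the claim.

Now put $a_0=s$. Let $a_{i+1}$ be the first of $a_i+2\ell,\,a_i+4\ell,\dots$ such that $[a_i,a_{i+1}]$ moves in $V$, stopping when we reach $t$. By the claim, this cuts $[s,t]$ into boundedly many pieces. Each is the union of an interval that does not move in $V$ and an interval of length at most $2\ell$. These contribute $C$ and $C\ell$ to $D_V$, by (B4) and the first claim.
\end{proof}

The next lemma says that a regular interval is a bottleneck for every path that follows it in $\C(V)$.

\begin{lemma}\label{neck}
Let $[s,t]$ be $\ell$--regular for $V$. Let $c\in[s,t]$ satisfy $d_V(\mu_c,\mu_s)\ge K/2$ and $d_V(\mu_c,\mu_t)\ge K/2$. Let $y$ lie between $y_-$ and $y_+$. Suppose that $d_V(y,\mu_c)\le K/100$, and that a geodesic from $\pi_V(y_-)$ to $\pi_V(y_+)$ passes within $K/100$ of $\pi_V(\mu_s)$ and $\pi_V(\mu_t)$. Then $D_V(y,\mu_c)\le C\ell$.
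\end{lemma}

\begin{proof}
Put $x=\mu_c$. Choose markings $x_-,x_+$ of the path, before and after $x$, whose $d_V$--distance from $x$ is about $K/3$. Then $D_V(x_-,x_+)\le C\ell$ by Lemma \ref{progress}. After exchanging $y_-$ and $y_+$ if necessary, the geodesics $[y_-,x_-]$ and $[x_+,y_+]$ of $\C(V)$ stay at distance at least $K/4$ from $x$.

Let $U\subsetneq V$ have $d_U(x,y)\ge M$. By (B2), $\partial U$ is within about $K/100$ of $x$ in $\C(V)$. By (B2) again, $d_U(x_\pm,y_\pm)\le M$. Betweenness gives
$$d_U(x,y)\le d_U(x,x_-)+M+d_U(y_-,y)\le2d_U(x_-,x_+)+3M+2B .$$
Apply (B4) to $(x,y)$ and to $(x_-,x_+)$, with a larger threshold for the first pair.
\end{proof}

\begin{lemma}\label{time}
Suppose $\partial V\subset P_u$ for all $u\in[s,t]$. Suppose there is $s'\in[s,t]$ with $d_V(\mu_s,\mu_{s'})\ge K/2$ and $D_V(\mu_s,\mu_{s'})\le\ell$, and that $t$ has a similar companion $t'\in[s,t]$. Then $D_V(\mu_s,\mu_t)\le t-s+C\ell$. If $V=S$, an endpoint of the geodesic needs no companion.
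\end{lemma}

\begin{proof}
The curves of $P_s\cup P_{s'}$ essential in $V$ form a filling collection $F$ with $i(\mu_s|_V,F)\le Ce^\ell$. At an endpoint of the geodesic, take the marking itself for $F$. Define $F'$ in the same way at $t$. Every curve of $F\cup F'$ has bounded extremal length at some time in $[s,t]$, so $i(F,F')\le Ce^{t-s}$. Apply (\ref{submult}) twice.
\end{proof}

\section{Reduction to junction counts}

We now find a substitute for the decomposition $wvw^{-1}$. Write $|g|_{\C}=d_S(\mu,g\mu)$.

\begin{proposition}\label{decomp}
Let $0<\eta<1$. Every pseudo-Anosov $\psi$ has one of the following forms.
\begin{enumerate}[(a)]
\item $\psi=w\psi'w^{-1}$, where $2|w|+(1-\eta)|\psi'|\le|\psi|+C$ and $|\psi'|_{\C}\le C_\eta\log(2+|\psi'|)$.
\item $\psi=w\,g_1ug_2\,w^{-1}$. With $g_3=(g_2g_1)^{-1}$ and $\rho=|g_1|+|g_2|+|g_3|$, we have
$$2|w|+|u|+|g_1|+|g_2|\le|\psi|+\eta\rho+C,\qquad|u|+|g_3|\le\tau(\psi)+\eta\rho+C,$$
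and $\sum_j|g_j|_{\C}\le C_\eta\log(2+\rho)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu_t$ be the markings along $[o,\psi o]$. Put $\lambda=|\psi|_{\C}$, and let $H$ be the smaller of $\lambda/2$ and the Gromov product $(\psi^{-1}\mu|\psi\mu)_\mu$ in $\C(S)$. For $0<p<\lambda$ let $t(p)=\inf\{t:d_S(\mu,\mu_t)\ge p\}$. Put $t(p)=0$ for $p\le0$ and $t(p)=|\psi|$ for $p\ge\lambda$. By hyperbolicity,
\begin{equation}\label{fold}
\psi\mu_{t(p)}\text{ is close to }\mu_{t(\lambda-p)}\text{ in }\C(S)\qquad\text{for }0\le p\le H.
\end{equation}
For $i\ge1$ define times $a_i\le b_i\le c_i\le d_i$ by
\begin{align*}
a_i&=t(H-iK),& b_i&=t\big(\min\{H+iK,\lambda/2\}\big),\\
d_i&=t(\lambda-H+iK),& c_i&=t\big(\max\{\lambda-H-iK,\lambda/2\}\big).
\end{align*}
The numbers $r_i=(b_i-a_i)+(d_i-c_i)$ are non-decreasing, eventually constant, and bounded below by a positive constant.

Let $\eps$ be small in terms of $\eta$. Take the least $i\ge4$ that differs by more than $4$ from both $H/K$ and $(\lambda/2-H)/K$, and satisfies $r_{i+3}\le(1+\eps)r_{i-3}$. Put $r=r_i$ and $\ell=\eps r+1$. By minimality,
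\begin{equation}\label{logi}
i\le C_\eps\log(2+r).
\end{equation}

Each of the four sequences, restricted to the indices $i-3,\dots,i+3$, spans a time window of length at most $\ell$. Either the window is a single point, or each change of index advances about $K$ in $\C(S)$. In the second case we call the window \emph{proper}. A thin interval cannot contain a whole such advance. So the part of a proper window with indices $i-2,\dots,i+2$ is $\ell$--regular for $S$. By Lemma \ref{progress}, its markings are within $D$--distance $C\ell$ of each other. This supplies the companions in each use of Lemma \ref{time} below.

If the $a$ and $d$ windows are points, then $a_i=0$ and $d_i=|\psi|$, and we put $w=1$. Otherwise choose $w$ with $w\mu$ at bounded distance from $\mu_{a_i}$. By (\ref{fold}) and Lemma \ref{neck}, $D(\psi w\mu,\mu_{d_i})\le C\ell$. Lemma \ref{time}, applied to $[0,a_i]$ and $[d_i,|\psi|]$, gives in both cases
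\begin{equation}\label{wbound}
2|w|\le|\psi|-(d_i-a_i)+C\ell .
\end{equation}

Suppose the $b$ and $c$ windows are points. Then $b_i=c_i$ and $r=d_i-a_i$. For $\psi'=w^{-1}\psi w$, Lemma \ref{time} gives $|\psi'|\le r+C\ell$. From $|\psi|\le2|w|+|\psi'|$ and (\ref{wbound}) we get $r\le|\psi'|+C\ell$. Also $|\psi'|_{\C}\le Ci$. With (\ref{logi}), this proves (a).

Suppose instead that these windows are proper. Choose $g_1,u$ so that $wg_1\mu$ and $wg_1u\mu$ are at bounded distance from $\mu_{b_i}$ and $\mu_{c_i}$. Define $g_2$ by $\psi=wg_1ug_2w^{-1}$. Lemma \ref{time} gives
$$|g_1|\le b_i-a_i+C\ell,\qquad|u|\le c_i-b_i+C\ell,\qquad|g_2|\le d_i-c_i+C\ell .$$
Hence $2|w|+|u|+|g_1|+|g_2|\le|\psi|+C\ell$. As before, the triangle inequality gives $r\le|g_1|+|g_2|+C\ell$, so $r\le2\rho+C$. Also $|g_j|_{\C}\le Ci$.

By (B6), the projection of $[o,\psi^po]$ to $\C(S)$ passes in order along the $\psi^j$--translates of the $b$ and $c$ windows, for $0\le j<p$. For $|i'-i|\le1$, choose times on this geodesic whose markings are close in $\C(S)$ to $\psi^j\mu_{b_{i'}}$ and $\psi^j\mu_{c_{i'}}$. By Lemma \ref{neck}, these markings are within $D$--distance $C\ell$ of $\psi^j\mu_{b_i}$ and $\psi^j\mu_{c_i}$ respectively. Apply Lemma \ref{time} between consecutive times with $i'=i$. Since $D(\mu_{c_i},\psi\mu_{b_i})=|g_3|+O(1)$, we obtain
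$$|\psi^p|\ge(p-1)(|u|+|g_3|-C\ell).$$
Letting $p\to\infty$ proves (b).
\end{proof}

\section{Junction counts}

The following estimate is proved in Sections \ref{cancel} and \ref{code}. We first deduce the main results from it.

\begin{theorem}\label{junction}
There is $0<\kappa<1$ such that the following hold for all $R,T\ge0$.
\begin{enumerate}[(i)]
\item The number of non-pseudo-Anosov $\psi$ with $|\psi|\le R$ and $\tau(\psi)\le T$ is at most$$\exp\big(\tfrac h2R+(\tfrac h2-1)T+o(R)\big),$$
where $o(R)$ is independent of $T$.
\item The number of pseudo-Anosov $\psi$ with $|\psi|\le R$, $\tau(\psi)\le T$ and $|\psi|_{\C}\le R^{1/3}$ is at most $Ce^{h(R+T)/2-\kappa R}$.
\item The number of triples with $g_1g_2g_3=1$, $\sum|g_j|\le R$ and $\sum|g_j|_{\C}\le R^{1/3}$ is at most $Ce^{(h/2-\kappa)R}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{second}]
The upper bound is (i). For the lower bound, fix a nonseparating curve $\alpha_0$. Every nonseparating curve $\alpha$ equals $w_\alpha\alpha_0$ for some $w_\alpha$ with $|w_\alpha|\le\log i(\alpha,\mu)+C$. To see this, complete $\alpha$ to a marking by surgery along arcs of $\mu$. By (B5), at least $ce^{hr}$ curves have $|w_\alpha|\le r$, for some $c>0$ and all $r\ge0$. For bounded $T$, the Dehn twists about these curves give the required bound.

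Let $T$ be large, and let $V=S\setminus\alpha_0$, so that $h_V=h-2$. Consider the cosets of the group of twists about $\alpha_0$ in the stabilizer of $\alpha_0$. By (B4), (B5) and Minsky's product region theorem \cite{Mi}, at least $ce^{(h-2)T}$ cosets each contain at least $ce^T$ elements $v$ with $|v|\le T$. In each coset, all elements but at most one have $\alpha_0$ in their canonical reduction system. Conjugate these by the $w_\alpha$ with $|w_\alpha|\le(R-T)/2$. Each resulting element arises at most $h/2$ times, since $\alpha$ lies in its canonical reduction system. This gives $\gtrsim e^{h(R-T)/2}e^{(h-1)T}$ reducible elements with $|\psi|\le R$ and $\tau(\psi)\le T$. Passing from $o$ to $X,Y$ changes $R$ by a constant.
\end{proof}

\begin{lemma}\label{tight}
We have $\N(R,T)\le Ce^{h(R+T)/2}$. For every $\delta>0$ there is $A$ with the following property. If $T\ge A$, then all but $\delta e^{h(R+T)/2}$ of the elements counted by $\N(R,T)$ have the form $g^{-1}vg$ with
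$$|g|\le\tfrac12(R-T)+A,\qquad|v|\le T+A .$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{decomp} with $\eta=\kappa/2h$. The logarithmic bounds there are at most $j^{1/3}$ once the size $j$ of the junction is large. Junctions of bounded size are finite in number.

In case (a), consider the $\psi'$ with $j-1<|\psi'|\le j$. They satisfy $\tau(\psi')\le\min\{j,T\}$. By Theorem \ref{junction}(ii), and the bound on the number of $w$, the number of $\psi$ of type (a) is at most
$$C\sum_{j}e^{\frac h2(j+\min\{j,T\})-\kappa j}\,e^{\frac h2(R-(1-\eta)j)}\le Ce^{\frac h2(R+T)-\frac\kappa2T}.$$

In case (b), fix $g_1,g_2$. Sum over the integers $j\le T-|g_3|+\eta\rho+C$, where $j-1<|u|\le j$. The number of pairs $(u,w)$ is at most
$$C\sum_je^{hj}\,e^{\frac h2(R-j-|g_1|-|g_2|+\eta\rho)}\le Ce^{\frac h2(R+T-\rho)+\frac\kappa2\rho}.$$
Apply Theorem \ref{junction}(iii) to $(g_2,g_1,g_3)$. The number of $\psi$ of type (b) with $\rho\ge A_0$ is then at most $Ce^{h(R+T)/2-\kappa A_0/2}$. Taking $A_0=0$ proves the upper bound.

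By that bound, at most $Ce^{h(R+T-A_0)/2}$ of our elements have $\tau<T-A_0$. For large $A_0$ and $T$ we may therefore keep only those of type (b) with $\rho\le A_0$ and $\tau\ge T-A_0$. Put $g=w^{-1}$ and $v=g_1ug_2$. Then $|v|\le T+2A_0+C$. Since $|v|\ge\tau(\psi)$, we also have $2|g|\le R-T+2A_0+C$.
\end{proof}

The next lemma is a qualitative form of results of Miyachi \cite{Miy} and Arana-Herrera \cite{AH2}.

\begin{lemma}\label{rankone}
Suppose $|g_n|\to\infty$, $\xi_{g_n}\to\xi$ and $\xi_{g_n^{-1}}\to\eta$, with $\xi$ generic. Then $e^{-|g_n|}g_nG\to i(G,\eta)\,\xi$, uniformly for $G$ in compact subsets of $\MF$.
\end{lemma}

\begin{proof}
Let $G_n\to G$ and $F_n=e^{-|g_n|}g_nG_n$. By (\ref{ext}), the $F_n$ are bounded and $i(F_n,\xi_{g_n})\le e^{-2|g_n|}\|G_n\|\to0$. So every limit point is a multiple $c\xi$. Let $\xi_n'$ be the unit foliation expanded along $[o,g_no]$. Then $i(\xi_{g_n},\xi_n')=1$ and $g_n^{-1}\xi_n'=e^{|g_n|}\xi_{g_n^{-1}}$. Passing to the limit in $i(F_n,\xi_n')=i(G_n,\xi_{g_n^{-1}})$ gives $c=i(G,\eta)$.
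\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The upper bound is in Lemma \ref{tight}. Put $R'=(R-T)/2$, and let $T,R'\to\infty$. Fix a continuous non-increasing function $\vartheta$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $g,v\in\Gamma$ set
$$\theta_A(g,v)=\vartheta(|g|-R'-A)\,\vartheta(|v|-T-A),\qquad
\omega_A(g,v)=\frac{\theta_A(g,v)}{\max\{1,\sum_{z\in\Gamma}\theta_A(zg,zvz^{-1})\}}.$$
The pairs with $g^{-1}vg=\psi$ form one orbit of the action $(g,v)\mapsto(zg,zvz^{-1})$. Their weights $\omega_A$ add up to $\min\{1,\sum\theta_A\}$. Let $\N_A$ be the sum of $\omega_A(g,v)$ over the pairs for which $g^{-1}vg$ is counted by $\N(R,T)$. By Lemma \ref{tight}, for $A$ large in terms of $\delta$,
\begin{equation}\label{squeeze}
0\le\N(R,T)-\N_A\le\delta e^{h(R+T)/2}.
\end{equation}

Attach to $(g,v)$ the point $\big(e^{|g|-R'}\xi_g,\ \xi_{g^{-1}},\ e^{|v|-T}\xi_v,\ \xi_{v^{-1}}\big)$. By (\ref{bisector}), the counting measure of these points, divided by $e^{h(R+T)/2}=e^{hR'}e^{hT}$, converges vaguely to
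$$\mathfrak m^{-2}\,\Th\otimes\bTh\otimes\Th\otimes\bTh .$$
Consider any sequence of $(R,T,g,v)$ whose points converge to $(\zeta,\eta,F_+,F_-)$. Assume that these four foliations are generic and pairwise non-proportional, which is true almost everywhere. By Lemma \ref{rankone}, uniformly on compact sets,
$$e^{-R'}gG\to i(G,\eta)\zeta,\qquad e^{-T}vG\to i(G,F_-)F_+,\qquad e^{-T}v^{-1}G\to i(G,F_+)F_- .$$
We draw three conclusions.

First, $d(X,g^{-1}vgY)=d(gX,vgY)$, so (\ref{ext}) gives
$$e^{d(X,g^{-1}vgY)-R}\longrightarrow\|\eta\|_X\|\eta\|_Y\;i(\zeta,F_+)\,i(\zeta,F_-).$$

Second, let $\mathcal U_\pm$ be narrow open cones around $F_\pm$. Eventually $v^{\pm1}$ maps $\mathcal U_\pm$ into itself. There it multiplies norms by $e^Ti(F_+,F_-)$, up to a factor that tends to $1$ as the cones shrink. Since $F_+$ and $F_-$ fill, eventually every curve is sent into $\mathcal U_+$ by $v$ or into $\mathcal U_-$ by $v^{-1}$. So no curve is periodic, and $v$ is pseudo-Anosov. Its stretch factor is the growth rate of any curve. Hence
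$$e^{\tau(v)-T}\longrightarrow i(F_+,F_-).$$

Third, for each $z\in\Gamma$, (\ref{ext}) gives
$$e^{|zg|-R'}\to\|z\zeta\|,\qquad e^{|zvz^{-1}|-T}\to\|zF_+\|\,\|zF_-\|.$$
Only a fixed finite set of $z$ contributes to the denominator of $\omega_A$. Indeed, suppose $\theta_A(zg,zvz^{-1})>0$, and put $y=z^{-1}o$. Then $d(y,go)\le R'+A+1$ and $d(y,vgo)\le R'+T+2A+2$. So for a fixed curve $G_0$, the foliations $e^{-R'}gG_0$ and $e^{-R'-T}vgG_0$ have bounded norm at $y$. They converge to nonzero multiples of $\zeta$ and $F_+$, which fill. By (\ref{ext}) we get $\|\cdot\|\le C'\|\cdot\|_y$, with $C'$ constant along the sequence. Thus $y$ stays in a bounded set.

So the summand of $\N_A$ converges along every sequence approaching almost every point. We have discarded the points where one of the first two limits equals $1$; they form a null set by homogeneity. The summand is bounded and supported in a fixed compact set. Hence $e^{-h(R+T)/2}\N_A$ converges to the integral of the limit function.

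The measure $\Th\otimes\Th\otimes\bTh$ on the triples $(\zeta,F_+,F_-)$ is the quotient of $\Th^3$ by the scaling $(\zeta,t^{-1}F_+,tF_-)$, with Haar measure $h\,dt/t$. It is therefore $\Gamma$--invariant, and we can fold the integral to the quotient by $\Gamma$. There the limit weights add up to a function that increases to $1$ as $A\to\infty$. By (\ref{squeeze}) and monotone convergence, $e^{-h(R+T)/2}\N(R,T)$ tends to
$$\mathfrak m^{-2}\int\operatorname{vol}\Big(\Gamma\backslash\big\{\|\eta\|_X\|\eta\|_Y\,i(\zeta,F_+)i(\zeta,F_-)\le1,\ \ i(F_+,F_-)\le1\big\}\Big)\,d\bTh(\eta).$$
Rescale $\zeta$ and use $\int(\|\eta\|_X\|\eta\|_Y)^{-h/2}d\bTh=\Lambda(X,Y)$. The limit becomes $\mathfrak m^{-2}\Lambda(X,Y)\mathfrak v'$, where $\mathfrak v'$ is the same volume without the factor $\|\eta\|_X\|\eta\|_Y$.

Let $s_1,s_2,s_3$ be the logarithms of $i(F_+,F_-)$, $i(\zeta,F_+)$ and $i(\zeta,F_-)$. By homogeneity in each foliation, their distribution on $\Gamma\backslash\MF^3$ is $Qe^{h(s_1+s_2+s_3)/2}ds_1ds_2ds_3$ for some $Q\in(0,\infty]$. Thus $\mathfrak v=Q(2/h)^3$, and $\mathfrak v'=(Q/h)(2/h)^2=\mathfrak v/2$. The upper bound shows that $\mathfrak v$ is finite.
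\end{proof}

\section{Cancellation}\label{cancel}

In this section we show that most of the motion along $[o,\psi o]$ is either repeated or paid for by $\tau(\psi)$. We begin with a fact that is uniform in $\psi$.

\begin{lemma}\label{ladder}
There are integers $m$ and $J\ge3$, depending only on $S$, such that the following hold for $\psi\in\Gamma$ and $f=\psi^m$.
\begin{enumerate}[(i)]
\item If $\psi$ is not pseudo-Anosov, then $f$ fixes a curve.
\item Let $U$ be a domain with $fU\ne U$. There is $i_0\in\mathbb Z\cup\{\pm\infty\}$ such that the $\pi_U(f^i\mu)$ with $i<i_0$ are close to each other, and so are those with $i>i_0$.
\item Let $\psi$ be pseudo-Anosov and $\alpha$ a curve. There is $j_0$ such that the $\pi_\alpha(\psi^j\mu)$ with $j\le j_0$ are close to each other, and so are those with $j\ge j_0+J$.
\end{enumerate}
\end{lemma}

\begin{proof}
A uniform power $f_0$ of $\psi$ acts trivially on $H_1(S;\mathbb Z/3)$. By \cite{Iv}, $f_0$ is pure, and it preserves any domain whose boundary it preserves. Let $f$ be a large uniform power of $f_0$. This gives (i).

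In (ii), some curve $\beta\subset\partial U$ is not fixed by $f_0$. So $\beta$ meets a domain $A$ that is a pseudo-Anosov component of $f_0$, or a twisting annulus bordering no such component. By (B1), $f$ has large translation length on $\C(A)$. Hence $\beta_i=f^i\beta$ is far from $\beta$ in $\C(A)$ for all $i\ne0$. In particular the domains $f^iU$ pairwise overlap.

We claim that the $\pi_U(\beta_i)$ with $i>0$ are all close to one point $z_+$, and those with $i<0$ to one point $z_-$. If $U$ overlaps $A$, they are all close to $\pi_U(\partial A)$ by (B3). Otherwise $U\subsetneq A$. Then a geodesic of $\C(A)$ between two $\beta_i$ with indices of the same sign stays far from $\beta$, and (B2) applies.

For $i<i'$, apply (B3) to the marking $\mu$ and the domains $f^{-i}U$ and $f^{-i'}U$. After translating, it says that $\pi_U(f^i\mu)$ is close to $z_-$ or $\pi_U(f^{i'}\mu)$ is close to $z_+$. Let $i_0$ be the infimum of the $i$ for which the first alternative fails. This proves (ii).

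For (iii), project to a quasi-axis of $\psi$ in $\C(S)$. By (B1), the projections of $\psi^j\mu$ advance at a definite linear rate. So with at most $J$ exceptions they lie well before or well after the projection of $\alpha$. A geodesic between two $\psi^j\mu$ on the same side stays far from $\alpha$. Apply (B2).
\end{proof}

\subsection{Cycles and steps}

A \emph{cycle} is a tuple $(g_1,\dots,g_k)$ counted in Theorem \ref{junction}. Thus $k=1$ in families (i) and (ii), and $k=3$ in family (iii). Put $\psi=g_1\cdots g_k$. Let $x_0=\mu$, $x_j=g_1\cdots g_j\mu$ for $1\le j\le k$, and $x_{j+k}=\psi x_j$ for all $j$. \emph{Side $j$} is the path of markings from $x_j$ to $x_{j+1}$ given by Section \ref{markings}, chosen $\psi$--equivariantly. Sides $0,\dots,k-1$ form a path $\mu_t$ of duration at most $R$, and each has its own thin intervals. The \emph{reverse} cycle $(g_k^{-1},\dots,g_1^{-1})$ belongs to the same family. For it we use the same pants decompositions and thin intervals in reverse order.

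Fix a small $\eps>0$, and let $R$ be large in terms of $\eps$. There is an integer $N$ with $\sqrt R\le N\le C_\eps\sqrt R$ such that, for
$$L=R/N\qquad\text{and}\qquad\ell=\eps L,$$
at most $\eps N$ thin intervals are longer than $\ell$. Indeed, at most $h/2$ thin intervals contain any given time, so
$$\int_0^\infty\#\{I:|I|>s\}\,ds=\sum|I|\le hR/2 .$$
Each power of two $N$ that fails contributes at least $\eps^2R/2$ to the part of this integral over $[\eps R/2N,\eps R/N]$. So at most $h/\eps^2$ powers of two fail. Note that $N\ell=\eps R$ and $\log R\le\ell$.

Call the thin intervals longer than $\ell$ \emph{long}. Divide each side into as few equal \emph{steps} of length at most $L$ as possible. Write the steps as $[t_n,t_{n+1}]$, with lengths $L_n$. There are at most $N+3$ of them. A step is \emph{bad} if it contains an endpoint of a long interval of its side, and \emph{good} otherwise. At most $4\eps N$ steps are bad.

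For a good step, let $\sigma_n$ be the multicurve formed by the curves whose long intervals contain it. A component $V$ of $S\setminus\sigma_n$ other than a pair of pants is a \emph{factor}, and $(n,V)$ is a \emph{pair}. The step is $\ell$--regular for each of its factors, and
$$\sum_Vh_V=h-2|\sigma_n|.$$
Within a side, $\sigma_n$ changes only across endpoints of long intervals. So at most $C\eps N$ distinct domains occur as factors.

The \emph{size} of a pair is $D_V(\mu_{t_n},\mu_{t_{n+1}})$. By Lemma \ref{progress} it is at most $L_n+C\ell$. The \emph{weight} of the pair is $h_V$ times its size. Reversing the cycle changes sizes by at most $C\ell$, because inside $V$ it only changes the twisting about curves with $|I_\alpha|\le\ell$. A pair is \emph{active} if $d_V(\mu_{t_n},\mu_{t_{n+1}})\ge10K$. Inactive pairs have size at most $C\ell$.

An active pair is \emph{old} if there are $\chi\in\Gamma$ and times $0\le u<v\le t_n$ on a common side such that
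\begin{equation}\label{old}
d_V(\mu_{t_n},\chi\mu_v)\le K/200,\qquad d_V(\mu_{t_{n+1}},\chi\mu_u)\le K/200 .
\end{equation}
It is old for the reverse cycle if the same holds with $t_{n+1}\le u<v$.

\subsection{Repeated steps}

For each factor $V$, approximate the projections to $\C(V)$ of the sides between $x_{-2mk}$ and $x_{2mk}$ by a tree. Cut the tree at its branch points and at the images of the $x_j$. This gives boundedly many \emph{arcs}. An active pair $(n,V)$ is \emph{deep} if its step lies in one arc, at distance at least $K$ from the ends of the arc. A deep pair \emph{survives} if none of these sides runs through its arc in the opposite direction.

\begin{lemma}\label{repeat}
All but $C\eps N$ active pairs survive, are old, or are old for the reverse cycle.
\end{lemma}

\begin{proof}
It is enough to bound by $C$ the number of exceptions with a given $V$ and a given side. By (M4), the active steps follow each other along a geodesic of $\C(V)$. So boundedly many come within $K$ of a cut point, and the others are deep.

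Fix an arc that is traversed backwards by a side. That side is the image under a power $\chi$ of $\psi$ of one of the sides $0,\dots,k-1$. Each deep step $n$ in the arc then satisfies (\ref{old}) for some times $u_n<v_n$ on the latter side. It is an exception only if $v_n>t_n$ and $u_n<t_{n+1}$. Suppose that two exceptional steps $n<n'$ in this arc have another active step between them. Since the order is reversed, $v_{n'}<u_n$. Then $t_{n'}<v_{n'}<u_n<t_{n+1}$, which is impossible. So the arc contains at most two exceptions.
\end{proof}

\subsection{Surviving steps}

Let $W_0$ be the total weight of the surviving pairs. If $\psi$ is pseudo-Anosov and $\mathcal O$ is the $\psi$--orbit of a curve $\alpha$, put
$$n(\mathcal O)=\tw_\alpha(\psi^{j_0}\mu,\psi^{j_0+J}\mu),$$
with $j_0$ as in Lemma \ref{ladder}(iii). This is well defined up to bounded error.

\begin{lemma}\label{survive}
If $\psi$ is not pseudo-Anosov, then $W_0\le(h-2)\tau(\psi)+C\eps R$. If it is, then
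$$W_0+2\sum_{\mathcal O}\log^+|n(\mathcal O)|\le h\tau(\psi)+C\eps R,$$
where $\mathcal O$ runs over the orbits of the curves that have a long interval.
\end{lemma}

\begin{proof}
Discard the pairs of size at most $C_1\ell$ and the orbits with $\log^+|n(\mathcal O)|\le C_1\ell$, where $C_1$ is a large constant. This costs at most $C\eps R$. Let $f=\psi^m$, let $p$ be large, and let $\nu_t$ be the markings along $[o,f^po]$. For each surviving pair $(n,V)$ and each $m\le j<m(p-1)$, the $\psi^j$--translate of the step projects to a \emph{segment} of $\C(U)$, where $U=\psi^jV$. The segment inherits the size of the pair.

\emph{Step 1. The path $\pi_U(\nu_t)$ passes close to every segment in $\C(U)$, and distinct segments overlap by a bounded amount only.}
Put $q_i=\pi_U(f^i\mu)$, and call the sides between $f^i\mu$ and $f^{i+1}\mu$ \emph{block $i$}. Let our segment belong to block $i$, so that $1\le i\le p-2$. A path in a tree crosses an arc alternately in the two directions. Hence blocks $i-1,i,i+1$ together cross the arc of our segment exactly once. So the segment lies close to $[q_i,q_{i+1}]$ and to $[q_{i-1},q_{i+2}]$. Its distance from every other side of these three blocks is at least about $K$. Segments on a common side overlap boundedly, by (M4).

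If $fU\ne U$, then $i_0\in\{i,i+1\}$ in Lemma \ref{ladder}(ii). Thus $q_0$ is close to $q_{i-1}$, and $q_p$ is close to $q_{i+2}$. Also, every segment in $\C(U)$ belongs to one of the three blocks. If $fU=U$, our segment lies in the part of $[q_i,q_{i+1}]$ that is far from the two adjacent segments $[q_{i-1},q_i]$ and $[q_{i+1},q_{i+2}]$, and (B6) applies. In both cases the claim follows.

\emph{Step 2. Each segment takes time.}
Trim about $K$ from both ends of a segment $s$. Choose a time interval $J_s$ during which $\pi_U(\nu_t)$ runs along what remains. For $t\in J_s$, the point $\pi_U(\nu_t)$ is far from $q_0$ and from $q_p$. So $\partial U$ lies in the base of $\nu_t$, by (M2).

Apply Lemma \ref{neck} at the points at distance about $K$ and $2K$ from each end of $s$. With Lemma \ref{progress}, it shows that the corresponding $\nu_t$ are within $D_U$--distance $C\ell$ of the markings at the ends of the translated step. Lemma \ref{time} now gives
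$$|J_s|\ge\operatorname{size}(s)-C\ell .$$

Let $\psi$ be pseudo-Anosov. Each retained orbit $\mathcal O$ contains at least $mp-J$ curves $\alpha$ with $\tw_\alpha(\mu,f^p\mu)=n(\mathcal O)+O(1)$. Call these curves \emph{retained}. By (M3), their thin intervals $I_\alpha$ on $[o,f^po]$ have length at least $\log|n(\mathcal O)|-C$.

\emph{Step 3. Simultaneous segments lie in disjoint domains.}
Let $s\ne s'$ be segments in $\C(U)$ and $\C(U')$, and let $t\in J_s\cap J_{s'}$. By Step 1 and the trimming, $U\ne U'$. Suppose $U$ and $U'$ overlap. Both boundaries lie in the base of $\nu_t$, so $d_U(\mu,\partial U')$ and $d_{U'}(\mu,\partial U)$ are both large. This contradicts (B3).

Suppose $U'\subsetneq U$. Throughout $J_{s'}$, the base of $\nu_{t'}$ contains a fixed curve of $\partial U'$ that is essential in $U$. So $\pi_U(\nu_{t'})$ stays close to one point of the trimmed segment $s$. By Lemma \ref{neck}, the markings at the ends of $J_{s'}$ are within $D_U$--distance $C\ell$ of each other. By (B4) they are within $D_{U'}$--distance $C\ell$. Then $\operatorname{size}(s')\le C\ell$, contrary to the choice of $C_1$.

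In the same way, if $\alpha$ is retained and $I_\alpha$ meets $J_s$, then $\alpha$ is not essential in $U$. Otherwise, comparing markings just before and just after $I_\alpha$ would give $\log|n(\mathcal O)|\le C\ell$.

\emph{Step 4. Conclusion.}
At each time $t$, the base of $\nu_t$ has $h/2$ curves. Each segment with $t\in J_s$ uses $h_U/2$ of them, and each retained curve with $t\in I_\alpha$ uses one. By Step 3 no curve is used twice. Hence
$$\sum_sh_U|J_s|+2\sum_\alpha|I_\alpha|\le h\,|f^p| .$$
Divide by $mp$ and let $p\to\infty$. This proves the pseudo-Anosov case.

Otherwise $f$ fixes a curve $\gamma$. If a non-annular $U$ meets $\gamma$, then
$$d_U(\mu,f^p\mu)\le d_U(\mu,\gamma)+d_{f^{-p}U}(\mu,\gamma).$$
Only finitely many domains have $d_U(\mu,\gamma)\ge K$. So the sum of the $d_U(\mu,f^p\mu)$ exceeding $5K$, over non-annular $U$ meeting $\gamma$, is bounded independently of $p$. By Step 1, the $f$--translates of a single segment whose domain meets $\gamma$ would make this sum grow linearly. Hence no such segment exists. The domains in Step 3 then lie in $S\setminus\gamma$, so $\sum h_U\le h-2$ at each time. The same computation gives the first inequality.
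\end{proof}

\section{Proof of Theorem \ref{junction}}\label{code}

Let $W$ be the total weight of the active pairs, and $W_{\mathrm{new}}$ the weight of those that are not old. Consider the values of $W_{\mathrm{new}}$ for a cycle and for its reverse. By Lemma \ref{repeat}, their sum is at most $W+W_0+C\eps R$. It is therefore enough to count the cycles with
\begin{equation}\label{half}
W_{\mathrm{new}}\le\tfrac12(W+W_0)+C\eps R .
\end{equation}

We bound the number of possibilities for the markings $\mu_{t_n}$, one after another. They include the $x_j$, which determine the cycle up to bounded ambiguity.

First we fix a \emph{record}. It contains:
\begin{itemize}
\item $N$, and the number of steps on each side;
\item a numbering of the long intervals, their rounded lengths, and the steps containing their endpoints;
\item the rounded size of each pair, and whether it is active and whether it is old;
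\item the groups and heavy intervals defined below, and the rounded values of $\log^+|n(\mathcal O)|$.
\end{itemize}
There are $e^{O(N\log R)}=e^{o(R)}$ records. The record does not name any curve. Once $\mu_{t_n}$ is known, we specify which of its base curves carry which long intervals, and match its factors with the record. This takes $R^{C}\le e^{C\ell}$ choices per step.

\subsection{Twisting}

For a long interval $I=I_\alpha$ on side $j$, put $n(I)=\tw_\alpha(x_j,x_{j+1})$. In what follows, $\sum|I|$ is the sum over the long intervals. By (M3), the number of possibilities for the integers $n(I)$ is at most
\begin{equation}\label{tw1}
\exp\Big(\sum|I|+C\eps R\Big).
\end{equation}

In families (ii) and (iii) we can do better. Group the long intervals by the $\psi$--orbit $\mathcal O$ of their curve. In family (ii) we have
$$\tw_{\psi^{-j}\alpha}(\mu,\psi\mu)=\tw_\alpha(\psi^j\mu,\psi^{j+1}\mu)+O(1).$$
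By Lemma \ref{ladder}(iii), at most $J$ curves of $\mathcal O$ have twisting larger than some constant $C_0$ in absolute value. Their twisting numbers add up to $n(\mathcal O)+O(1)$. In family (iii), an orbit is a single curve, and its twisting numbers on the three sides add up to $O(1)$. There we put $n(\mathcal O)=0$.

Call a long interval \emph{heavy} if $|n(I)|>C_0$. The other long intervals allow boundedly many values each. A thin interval that is not long carries twisting at most $Ce^\ell$. So in each group, the value for the longest heavy interval is determined, up to $Ce^\ell$ choices, by $n(\mathcal O)$ and the values for the other heavy intervals. That interval accounts for at least $1/J$ of the heavy length in its group. The number of possibilities is therefore at most
\begin{equation}\label{tw2}
\exp\Big(\big(1-\tfrac1J\big)\sum|I|+\sum_{\mathcal O}\log^+|n(\mathcal O)|+C\eps R\Big).
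\end{equation}
From now on the $n(I)$ are fixed.

\subsection{Bad steps}

For each $\alpha\in P_{t_n}$ whose long interval has its maximum in $[t_n,t_{n+1})$, twist $\mu_{t_n}$ about $\alpha$ by $n(I_\alpha)$. Call the resulting known marking $x$. By (M3),
$$d_\alpha(x,\mu_{t_{n+1}})\le Ce^L\qquad\text{for all }\alpha\in P_{t_n}\cup P_{t_{n+1}} .$$
Indeed, any other thin interval that ends in this step is either not long or contained in the step. By Lemma \ref{speed} and (B5), there are at most $e^{CL}$ possibilities for $\mu_{t_{n+1}}$. All bad steps together contribute at most $e^{C\eps R}$.

\subsection{Good steps}

By (M3), the twisting about $\sigma_n$ changes by a bounded amount during the step. So $\mu_{t_{n+1}}$ is determined, up to boundedly many choices, by $\mu_{t_n}$ and the restrictions $\mu_{t_{n+1}}|_V$ to the factors. By (B5), an inactive pair allows $e^{C\ell}$ possibilities, and an active pair allows $Ce^{\text{weight}}$. We show that an old pair allows only $e^{C\ell}$.

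Let $\chi,u,v$ be as in (\ref{old}), and put $V'=\chi^{-1}V$. Let $y_-,y_+$ be the first and last of the already known markings on the side containing $u$ and $v$. Then $\mu_u$ and $\mu_v$ lie between them, so $d_{V'}(y_-,y_+)\ge K$. By (B4) and (M4), there are at most $CR$ non-annular domains with this property. We specify the side and $V'$.

For each integer $q$, choose a marking $y(q)$ between $y_-$ and $y_+$ with $d_{V'}(y_-,y(q))=q$, if one exists. This choice is made once and for all, and depends only on $y_\pm$, $V'$ and $q$.

Let $a,b$ be times in our step at $d_V$--distance about $K$ from its start and from its end. By (\ref{old}) there is $a'\in[u,v]$ with $\chi\mu_{a'}$ within about $K/200$ of $\mu_a$ in $\C(V)$. Put $q_a=d_{V'}(y_-,\mu_{a'})$, so that $q_a\le CR$. Then $y(q_a)$ exists, and it is close to $\mu_{a'}$ in $\C(V')$ by hyperbolicity. Define $q_b$ in the same way. We specify $q_a$ and $q_b$. Lemmas \ref{neck} and \ref{progress} give
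$$D_V\big(\chi y(q_a),\mu_{t_n}\big)\le C\ell,\qquad D_V\big(\chi y(q_b),\mu_{t_{n+1}}\big)\le C\ell .$$
By the first inequality and (B5), there are $e^{C\ell}$ possibilities for the marking $\chi(y(q_a)|_{V'})$ of $V$. Each determines, up to boundedly many choices, the map induced by $\chi$ from the curves of $V'$ to those of $V$. The second inequality then leaves $e^{C\ell}$ possibilities for $\mu_{t_{n+1}}|_V$. The specifications cost $R^C\le e^{C\ell}$.

All good steps together therefore contribute at most $\exp(W_{\mathrm{new}}+C\eps R)$.

\subsection{Conclusion}

Let $\sum^*$ denote the sum over all good steps in family (i). In families (ii) and (iii), let it denote the sum over the good steps with $\sigma_n\ne\emptyset$. In these two families, (M4) shows that at most $R^{1/3}$ active pairs have $V=S$. Since $L\le\sqrt R$, their total weight is at most $C\eps R$. In all cases,
$$W\le{\sum}^*L_n\,(h-2|\sigma_n|)+C\eps R,\qquad\sum|I|\le{\sum}^*L_n|\sigma_n|+C\eps R .$$

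In family (i), combine these bounds with (\ref{half}), (\ref{tw1}) and Lemma \ref{survive}. The logarithm of the number of cycles is at most
$$\frac h2R+\frac{h-2}2\,T+C\eps R .$$
Since $\eps$ is arbitrary, this proves (i).

In families (ii) and (iii), use (\ref{tw2}) instead, and put $T=0$ in family (iii). Lemma \ref{survive} gives
$$\tfrac12W_0+\sum_{\mathcal O}\log^+|n(\mathcal O)|\le\tfrac h2T+C\eps R .$$
So the logarithm of the number of cycles is at most
$${\sum}^*L_n\Big(\frac h2-\frac{|\sigma_n|}J\Big)+\frac h2T+C\eps R\ \le\ \Big(\frac h2-\frac1J\Big)R+\frac h2T+C\eps R .$$
For small $\eps$, this proves (ii) and (iii) with $\kappa=1/2J$. Bounded values of $R$ are absorbed in the constant. \qed

\end{document}
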